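\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\X}{\mathcal X}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\wt}{\widetilde}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Soliton resolution for BBM]{Large solutions of the BBM equation in two and three dimensions: soliton resolution beyond a universal speed}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{BBM equation, soliton resolution, Liouville theorem, asymptotic stability}

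\begin{document}
\begin{abstract}
We consider the Benjamin--Bona--Mahony equation in dimensions two and three. There is a speed $c_*$, depending only on the dimension, such that in each region $x>bt$ with $b>c_*$, every $H^1$ solution converges strongly to a finite sum of solitary waves as $t\to+\infty$. No smallness, symmetry or decay is assumed. We also prove that solitary waves of every speed are asymptotically stable. Both results rest on a Liouville theorem for solutions of any size, obtained by continuing the Fourier transform along the complex level sets of the dispersion relation and using the sign of the quadratic nonlinearity.
\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Description of the problem}
We study real solutions of the Benjamin--Bona--Mahony (BBM) equation
\begin{equation}\label{BBM}
(1-\Delta)\partial_tu+\partial_x(u+u^2)=0,\qquad z=(x,y)\in\R\times\R^{d-1},\quad d=2,3.
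\end{equation}
This is the multidimensional form \cite{GW} of the long wave model of \cite{BBM}. It is a regularized Zakharov--Kuznetsov (ZK) equation, and for $d=2$ it models drift and Rossby waves with scalar nonlinearity \cite{Pe}. The Cauchy problem is globally well-posed in $H^1(\R^d)$, with conserved quantities
\[
M(u)=\int\rho,\quad \rho:=u^2+|\nabla u|^2,\qquad E(u)=\int e,\quad e:=u^2+\tfrac23u^3 .
\]
Throughout, a \emph{solution} is an $H^1$ solution defined for all $t\in\R$.

Linear waves move in the $x$ direction with velocity at most $1$. Each supersonic speed $c>1$ carries a solitary wave $Q_c(z-cte_1)$, where
\[
Q_c(z)=(c-1)Q(\mu z),\qquad \mu^2=1-1/c,
\]
and $Q$ is the positive radial $H^1$ solution of $\Delta Q-Q+Q^2=0$. Every positive $H^1$ solution is a translate of $Q$ \cite{GNN,Kw}. The soliton resolution conjecture predicts that only solitary waves remain ahead of the linear waves. The main difficulty is to exclude other nondispersive objects, such as moving breathers or bound clusters of solitons.

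Let us recall some known results. In one dimension, asymptotic stability of BBM solitary waves was studied by Miller--Weinstein \cite{MW}, El Dika \cite{ED} and Mizumachi \cite{Mi}. The last two works follow the strategy of Martel and Merle \cite{MM}, which combines monotonicity with a Liouville theorem near the soliton. Inelastic collisions were exhibited in \cite{MMM}. For ZK, asymptotic stability is due to C\^ote--Mu\~noz--Pilod--Simpson \cite{CMPS} in two dimensions and to Farah--Holmer--Roudenko--Yang \cite{FHRY} in three. These results concern solutions close to solitons.

For large data, resolution is known for integrable models, see e.g. \cite{ES}, and for energy-critical waves, along a sequence of times \cite{DJKM} or under radial symmetry \cite{JL}. For the critical generalized KdV equation, the dynamics up to the soliton mass was recently classified in \cite{ZLL}. We know of no large data classification for \eqref{BBM}, nor of an asymptotic stability theorem when $d\ge2$.

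\subsection{Main results}

\begin{thm}[Soliton resolution]\label{T1}
There is $c_*>1$, depending only on $d$, with the following property. Let $u$ be any solution of \eqref{BBM} and let $b>c_*$. Then there are $N\ge0$, speeds $c_1,\dots,c_N\ge b$ and points $z_i(t)\in\R^d$ such that, as $t\to+\infty$,
\begin{equation}\label{res}
\Big\|u(t)-\sum_{i=1}^NQ_{c_i}(\cdot-z_i(t))\Big\|_{H^1(x>bt)}\to0,
\end{equation}
$z_i(t)/t\to c_ie_1$, and $|z_i(t)-z_l(t)|\to\infty$ for $i\ne l$.
\end{thm}

\begin{rem}
The limit is taken over all times, and equal speeds are allowed. The symmetry $(t,z)\mapsto(-t,-z)$ gives the corresponding statement as $t\to-\infty$.
\end{rem}

We call a solution \emph{coherent with velocity} $v\in\R^d$ if
\begin{equation}\label{coh}
\lim_{|t|\to\infty}\int_{|z-vt|\ge\ve|t|}\rho(t,z)\,dz=0\qquad\text{for every }\ve>0.
\end{equation}

\begin{thm}[Liouville property]\label{T2}
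Let $U\ne0$ be coherent with velocity $v$, where $v_1>1$. Then $v=ce_1$ and $U(t,z)=Q_c(z-z_0-cte_1)$ for some $z_0$.
\end{thm}

\begin{rem}
Condition \eqref{coh} requires neither compactness of the orbit nor a rate of decay. Thus Theorem \ref{T2} excludes supersonic breathers of any size, and also pure collisions of solitons of equal speed.
\end{rem}

\begin{thm}[Asymptotic stability at every speed]\label{T3}
Let $1<b<c_0$. If $\|u(0)-Q_{c_0}\|_{H^1}$ is small enough, then \eqref{res} holds with $N=1$, $c_1$ close to $c_0$, and $z_1(t)/t\to c_1e_1$.
\end{thm}

\begin{rem}
We do not compute $c_*$, and for large data we make no claim in the region $x\le c_*t$. The threshold enters only through Lemma \ref{slow}, which bounds $E/M$ for coherent solutions with $v_1\le1$. If these satisfy $E\le M$, our proof gives Theorem \ref{T1} for all $b>1$.
\end{rem}

The proof of Theorem \ref{T2} is a nonlinear argument of Rellich type. The Fourier transform of a coherent solution can be singular only on a union of complex level sets of the dispersion relation. For $d\ge2$, almost all of these are connected to real frequencies, which removes the singularities. For linear equations this use of irreducibility is classical \cite{Ho,KV}, and the continuation principle goes back to Hartogs, see also \cite{HT}. To control the remaining singularity we use the sign of $u^2$ in the evolution of linear functionals $\int\psi u$. Mu\~noz \cite{Mu} and Mu\~noz--Ponce \cite{MP} used this sign, with bounded $\psi$, to exclude standing breathers for KdV. Here $\psi$ is an exponential.

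To reach Theorem \ref{T1}, we use the ergodic theorem to show that certain fluxes have a sign on average. The compactness argument is close in spirit to \cite{MV}. We then turn this sign into an almost monotonicity formula along rays.

\section{Local conservation laws}

Put $K=(1-\Delta)^{-1}$ and $h=K(u+u^2)$. Since $H^1\subset L^4$, \eqref{BBM} is the ordinary differential equation $u_t=-h_x$ in $H^1$. By local compactness and uniqueness, the flow is weakly continuous on bounded sets. Unless stated otherwise, constants may depend on a bound for $M$. Direct computation gives
\begin{equation}\label{laws}
\begin{aligned}
\partial_t\rho+\operatorname{div}j&=0,& j&=(u^2+\tfrac43u^3)e_1+2u\nabla h_x,\\
\partial_te+\operatorname{div}p&=0,& p&=(h^2+|\nabla h|^2)e_1-2h_x\nabla h .
\end{aligned}
\end{equation}
By the Pohozaev identities, $M(Q_c)$ has positive derivative in $c$, and
\[
\ga(c):=\frac{E(Q_c)}{M(Q_c)}=\frac{c(4c+2-d)}{6c-d}.
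\]
Here $\ga(1)=1$, and $\ga'$ lies between two positive constants on $[1,\infty)$. Define
\[
D_b:=p_1-be-\ga(b)(j_1-b\rho).
\]

A \emph{density} $f=f[u]$ is a linear combination of $\rho$, $e$ and the components of $j,p$. Write $f=f^0+f^1$, where $f^0$ is the part quadratic in $u$. Then $\int f^0=\int s_f(k)|\hat u|^2dk$. With $k=(\xi,\eta)$ and $\omega(k)=\xi/\jb k^2$,
\[
s_\rho=\jb k^2,\qquad s_e=1,\qquad s_j=\jb k^2\nabla\omega,\qquad s_p=\nabla\omega .
\]
Call $f$ \emph{coercive} if $s_f\gtrsim\jb k^2$. Since $\partial_\xi\omega\le1$, for $b>1$ the density $D_b$ is coercive, with symbol $(b-\partial_\xi\omega)(\ga(b)\jb k^2-1)$. So is $b\rho-n\cdot j$ for $n$ close to $e_1$.

A \emph{$\delta$-weight} is a bounded smooth $w>0$ with $|\nabla w|+|\nabla^2w|\le\delta w$. For small $\delta$, the identity $(1-\Delta)(wKg)=wg-2\nabla w\cdot\nabla Kg-(\Delta w)Kg$ gives
\begin{equation}\label{comm}
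\sum_{|\alpha|\le2}\|w\partial^\alpha Kg-\partial^\alpha K(wg)\|_2\le C\delta\|wg\|_2 .
\end{equation}
Hence every density satisfies
\begin{equation}\label{loc}
\int w^2|f^1|\le C\big(\|wu\|_2\|wu^2\|_2+\|wu^2\|_2^2\big),\qquad \int w^2|f|\le C\int w^2\rho .
\end{equation}

\begin{lem}\label{light}
Let $f$ be coercive. For $\delta>0$ small enough and every $\delta$-weight $w$,
\[
\int w^2f\ge\delta\int w^2\rho-C\sup_{\mathcal B}w^2,
\]
where $\mathcal B$ is the union of the \emph{heavy} unit lattice cubes, those on which $\int\rho\ge\delta$. The constants are uniform on compact sets of coercive densities.
\end{lem}
\begin{proof}
By \eqref{comm}, $\int w^2f^0[u]=\int f^0[wu]+O(\delta)\int w^2\rho$. With \eqref{loc} this gives $\int w^2f\ge C^{-1}\int w^2\rho-C\int w^2u^4$. On each cube, $\int u^4\le C(\int\rho)^2$. So the cubes that are not heavy contribute at most $C\delta\int w^2\rho$ to the last integral.
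\end{proof}

By \eqref{laws}, the time derivatives of $\int\chi\rho$ and $\int\chi e$ are $O(\|\nabla\chi\|_\infty)$. Let $u_n$ be solutions bounded in $H^1$ and let $T_n\to\infty$. Along a subsequence, the images of $\rho[u_n(T_ns)]dz$ and $e[u_n(T_ns)]dz$ under $z\mapsto z/T_n$ then converge vaguely, locally uniformly in $s$. We call the limits $\rho_s,e_s$ a \emph{blow-down}. If $u_n$ does not depend on $n$, these measures are tight and $\rho_0=M\delta_0$.

\begin{lem}\label{speed}
Let $U\neq0$ be a solution with a blow-down of the form $\rho_s=M\delta_{Z(s)}$. Then
\[
\frac1{T_n}\int_0^{sT_n}\!\!\int j\to MZ(s),\qquad \frac1{T_n}\int_0^{sT_n}\!\!\int p\to EZ(s).
\]
\end{lem}
\begin{proof}
The curve $Z$ is Lipschitz and $Z(0)=0$. By \eqref{loc}, every density has $o(1)$ norm in $L^1(|z/T_n-Z(s)|>\ve)$ at time $sT_n$. Test \eqref{laws} against $T_n\chi(z/T_n)$, where $\chi\in C_c^\infty$ and $\chi(z)=z$ on a large ball.
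\end{proof}

\begin{lem}\label{slow}
There is $c_*>1$, depending only on $d$, such that every coherent solution with $v_1\le1$ satisfies $E\le\ga(c_*)M$.
\end{lem}
\begin{proof}
In this proof constants depend only on $d$. Let $G$ be the kernel of $K$ and let $\Theta=-x\partial_xG$. Then $\Theta\ge0$, $\int\Theta=1$, and convolution with $\Theta$ has symbol $\partial_\xi\omega$. With $J=\int u^2(\Theta*u^2)$ we get
\[
\int p_1=\int(u+u^2)\,\Theta*(u+u^2)\ge J-2\|u\|_3^3-\|u\|_2^2 .
\]
We bound $\|u\|_3$ by Hedberg's method \cite{He}. Let $A$ be the maximal function of $|\nabla u|$ and let $B=(\Theta*u^2)^{1/2}$. For $0<\ell\le1$ we have $\Theta\gtrsim\ell^{2-d}$ on the ball of center $2\ell e_1$ and radius $\ell$. Comparing $u(z)$ with its mean on the ball of center $z-2\ell e_1$ and radius $\ell$ gives $|u|\le C(\ell A+\ell^{-1}B)$ a.e. Optimizing, $u^2\le C(AB+B^2)$. Therefore
\[
\|u\|_3^3\le C\|uB\|_2(\|A\|_2+\|B\|_2)\le CJ^{1/2}M^{1/2},
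\]
and so $\int p_1\ge2E-CM$. By Lemma \ref{speed}, $v_1E\ge2E-CM$. If $E>0$ and $v_1\le1$, this gives $E\le CM$.
\end{proof}

\section{Rigidity of supersonic coherent solutions}

In this section we prove Theorem \ref{T2}. Put $W(t,z)=U(t,z+vt)$. A function of $t$ is \emph{subexponential} if it is $O(e^{\ve|t|})$ for every $\ve>0$.

\subsection{Exponential localization}
Fix $b\in(1,v_1)$ and a unit vector $n$ so close to $e_1$ that $b\rho-n\cdot j$ is coercive and $n\cdot v>b$. Let
\begin{equation}\label{psi}
\psi(s)=\tfrac12(1+\tanh as),\qquad a>0\text{ small}.
\end{equation}
For $t_0\in\R$ and $L>0$ set $I(t)=\int\psi\big(n\cdot(z-vt_0)-L+b(t_0-t)\big)\rho[U(t)]$. By \eqref{coh}, $I(t)\to0$ as $t\to-\infty$, and the heavy cubes lie in $|z-vt|\le\ve|t|+C_\ve$. Lemma \ref{light} gives
\[
I'(t)\le C_\ve\exp\big(2a[\ve|t|-L-(n\cdot v-b)(t_0-t)]\big).
\]
Thus $I(t_0)\le C_\ve e^{2a(\ve|t_0|-L)}$ for small $\ve$. By symmetry the same holds in the direction $-n$. Taking a basis of such vectors $n$, we find $a_1>0$ such that
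\begin{equation}\label{sub}
\|e^{a_1|z|}W(t)\|_{H^1}\quad\text{is subexponential.}
\end{equation}

For $\zeta=r+ik\in\C^d$ write $\wt f(\zeta)=\int e^{\zeta\cdot z}f\,dz$ and
\[
q=\zeta\cdot\zeta,\qquad \beta=\frac{\zeta_1}{1-q},\qquad \la=\beta-v\cdot\zeta .
\]
For small $|r|$, the pair $(V,F)=(W,W^2)$ satisfies
\begin{equation}\label{ode}
\partial_t\wt V=\la\wt V+\beta\wt F .
\end{equation}
Subexponential growth then forces
\begin{equation}\label{duh}
\wt V(t,\zeta)=\beta\int_{\pm\infty}^te^{\la(t-s)}\wt F(s,\zeta)\,ds\qquad\text{if }\pm\re\la>0 .
\end{equation}
For real $\zeta$ we have $\wt{W^2}>0$, so $\wt W$ has the sign of $-\beta\la$. Near $0$, the real zeros of $\la$ form a hypersurface across which $\la$ changes sign, with normal $v-e_1$ at $0$. At a point of it where $\beta\neq0$, continuity would give $\wt W=0$ for all $t$, contradicting \eqref{ode}. So this hypersurface lies in $\{\zeta_1=0\}$. Hence $v=ce_1$ with $c>1$, and
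\begin{equation}\label{lambda}
\la=c\,\zeta_1\frac{q-\mu^2}{1-q}.
\end{equation}

\subsection{Holomorphic continuation}
In this subsection, \emph{admissible} means either ``subexponential'' throughout or ``of polynomial growth'' throughout. For $a,S>0$ let
\[
\Omega_{a,S}=\{\re q<a^2,\ |r|<S\}=\{|r|<R_{a,S}(k)\},\qquad R_{a,S}(k)=\min\big(S,\sqrt{a^2+|k|^2}\big).
\]
We write $f\in\A^m(a,S)$ if $\wt f(t,\cdot)$ extends holomorphically to $\Omega_{a,S}$ and, for all $a'<a$ and $S'<S$, the majorant
\[
f^*(t,k)=\sup_{|r|<R_{a',S'}(k)}|\wt f(t,r+ik)|
\]
has admissible norm $\|\jb k^mf^*(t)\|_2$. Put $\A^m(a)=\bigcap_S\A^m(a,S)$. By the Paley--Wiener theorem and the mean value inequality, $f\in\A^1(a,a)$ if and only if $\|e^{a'|z|}f(t)\|_{H^1}$ is admissible for all $a'<a$.

\begin{lem}\label{prod}
Let $a,b\le S$, $f\in\A^1(a,S)$ and $g\in\A^1(b,S)$. Then $fg\in\A^0(a+b,S+\min(a,b))$.
\end{lem}
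\begin{proof}
Decrease the parameters slightly, and put $R_1=R_{a,S}(k')$, $R_2=R_{b,S}(k-k')$. Then $R_1+R_2\ge R_{a+b,S+\min(a,b)}(k)$. For $|r|$ below this bound, consider
\[
(2\pi i)^{-d}\int\wt f(\zeta')\,\wt g(\zeta-\zeta')\,d\zeta'
\]
over a Lipschitz graph $\zeta'=\varrho(k')+ik'$ with $|\varrho|<R_1$ and $|r-\varrho|<R_2$. These graphs form a convex family, and $f^*(k')g^*(k-k')$ is integrable. By Stokes' theorem, the integral does not depend on the graph.

The choice $\varrho=rR_1/(R_1+R_2)$ is uniformly Lipschitz and remains allowed for nearby $\zeta$. So the integral is holomorphic in $\zeta$, equals $\wt{fg}$ for $r=0$, and is bounded by $C(f^**g^*)(k)$. Finally $\|f^**g^*\|_2\le\|f^*\|_{4/3}\|g^*\|_{4/3}$, and $\|f^*\|_{4/3}\le C\|\jb kf^*\|_2$ because $d\le3$.
\end{proof}

We use the following form of Hartogs' lemma.

\begin{lem}\label{hart}
Let $B\subset\C^{d-1}$ be a domain, let $B_0\subset B$ and $B_1\Subset B$ be nonempty open sets, and let $0<\ve<\ve_1$. There are $\delta,C>0$ with the following property. If $f(w,w')$ is holomorphic on
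\[
H=\big(\{|w|<\ve-\delta\}\times B\big)\cup\big(\{|w|<\ve_1\}\times B_0\big)
\]
and $f\in L^2(H)$, then its Taylor series in $w$ converges uniformly on $\{|w|\le\ve+\delta\}\times B_1$, with sum bounded by $C\|f\|_{L^2(H)}$.
\end{lem}
\begin{proof}
Let $\|f\|_{L^2(H)}=1$ and fix $\ve_2\in(\ve,\ve_1)$. The $n$-th coefficient is $O((\ve-2\delta)^{-n})$ on compact subsets of $B$, and $O(\ve_2^{-n})$ on a ball in $B_0$. By the three balls inequality it is $O([(\ve-2\delta)^{1-\theta}\ve_2^\theta]^{-n})$ on $B_1$, with $\theta>0$ independent of $\delta$. The bracket exceeds $\ve+\delta$ for small $\delta$.
\end{proof}

\begin{prop}\label{ext}
Let $V\in\A^1(a_1,a_1)$ for some $a_1>0$, and let \eqref{ode} hold for small $|r|$.
\begin{enumerate}
\item[(i)] If $F\in\A^0(a,S)$ and $a\le\mu$, then $V\in\A^1(a,S)$.
\item[(ii)] If $F\in\A^0(a)$ and $a>\mu$, then $\wt V$ extends holomorphically to $\{\re q<a^2,\ q\ne\mu^2,1\}$, and \eqref{duh} holds there. If it also extends across $q=\mu^2$ and $q=1$, then $V\in\A^1(a)$.
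\end{enumerate}
\end{prop}
\begin{proof}
We may take $a_1$ small. Work in the domain of $\wt F$, minus $\{q=\mu^2,1\}$. Formula \eqref{duh} defines $\wt V$ holomorphically off $\{\re\la=0\}$. Call a point \emph{regular} if all the functions $\wt V(t,\cdot)$ extend to a common neighborhood of it, with admissible supremum. Call it \emph{singular} otherwise. Points with $|r|<a_1$ are regular.

A \emph{leaf} is a level set $\{\la=\la_0\}$ with $\la_0\in i\R$. Leaves are smooth. Indeed, a critical point of $\la$ with $q\ne\mu^2$ has $\zeta_y=0$ and $1+q=c(1-q)^2$. Then $q>0$, so $\la$ is real and nonzero.

\smallskip\noindent\emph{Step 1. The singular points form an open and closed subset of each leaf.}
Take local coordinates $(\la,w')$ with $w'$ in a ball $B$, and suppose $(\la_0,w_0')$ is regular. Apply Lemma \ref{hart} with $w=\la-\la_0+\ve$, with $\ve_1$ close to $\ve$, $B_0$ a small ball about $w'_0$, and $B_1\supset B_0$ a ball. It extends $\wt V$ from the side $\re\la<0$ to a neighborhood of $\{\la_0\}\times B_1$. On the side $\re\la>0$ this extension agrees with $\wt V$ near $(\la_0,w'_0)$, hence everywhere. So all of $\{\la_0\}\times B$ is regular.

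\smallskip\noindent\emph{Step 2. Large frequencies.}
Let $S'<S$, where $S$ is arbitrary in case (ii). For $|r|\le S$ and large $|k|$, both $\beta$ and $\nabla\beta$ are $O(1/|k|)$, and $\la=\beta-c\zeta_1$. So the leaves are graphs over $\zeta_y$, with $r_1=O(1/|k|)$. Moving $r_y$ to $0$ and using Step 1, we see that all points with $|r|\le S'$ and $|k|$ large are regular.

Fix $\ve$ with $5\ve<\min(a_1,S-S')$. Given $k=(\xi,\eta)$, apply Lemma \ref{hart} with $w=\zeta_1-\ve-i\xi$, $\ve_1=2\ve$,
\[
B=\{|\re\zeta_y|<S'+\ve,\ |\im\zeta_y-\eta|<1\},\qquad B_0=B\cap\{|\re\zeta_y|<\ve\},
\]
and $B_1=\{|\re\zeta_y|<S',\ |\im\zeta_y-\eta|<\frac12\}$. The resulting $\delta$ and $C$ do not depend on $k$. For $|r_1|\ge\delta$ and large $|k|$, \eqref{duh} gives
\[
\jb k|\wt V(t,\zeta)|\le C\Phi(t,k),\qquad \Phi(t,k):=\int e^{-\delta|t-s|}F^*(s,k)\,ds.
\]
This covers the first part of $H$. The second part lies in $|r|<4\ve$, where we have the given majorant $V^*$. Therefore
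\[
\jb k^2\sup_{|r|<S'}|\wt V(t,r+ik)|^2\le C\Phi(t,k)^2+C\int_{|k'-k|\le2}\big(\Phi^2+\jb{k'}^2V^{*2}\big)(t,k')\,dk' .
\]
This is the required bound for large $|k|$. It remains to show that there are no singular points.

\smallskip\noindent\emph{Step 3. Proof of} (i).
The leaf $\la=0$ is $\{\zeta_1=0\}$, and on it we can move $r$ to $0$. Suppose that $\zeta^0$ is singular and $\la(\zeta^0)=-ic\theta$ with $\theta\ne0$. We treat $\theta>0$; complex conjugation gives the other case. Consider the singular points of this leaf with $\re q\le\re q(\zeta^0)$ and $|r|\le|\re\zeta^0|$. They form a compact set by Step 2. Let $\zeta$ minimize $|r|$ on it. Then $r\ne0$, and nearby points of the leaf are singular by Step 1.

If $d=3$, complex rotations of $\zeta_y$ preserve $\la$ and $q$, so minimality forces $\re\zeta_y$ and $\im\zeta_y$ to be parallel. Thus in both dimensions we may assume that only $\zeta_1,\zeta_2$ can be nonzero, with $r_2\ge0$. Put $\kappa=\mu^2-q$, so that $\re\kappa>0$. By \eqref{lambda}, the leaf is given by
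\[
\zeta_1=i\theta+Y,\qquad Y=\frac{i\theta}{c\kappa}.
\]
Hence $\im Y>0$, $k_1>0$, and $r_1$ has the sign of $\im\kappa$. Moreover $r_2k_2=-r_1k_1-\frac12\im\kappa$. Since $r\ne0$, it follows that
\[
r_2>0,\qquad r_1k_2\le0,\qquad k_2\im\kappa\le0 .
\]
The vector $\dot\zeta=(-Y\zeta_2,\ Y\zeta_1-\kappa/2)$ gives $\dot q=-\kappa\zeta_2$ and $\dot Y=\dot\zeta_1$, so it is tangent to the leaf. But
\[
\re\dot q=-r_2\re\kappa+k_2\im\kappa<0,\qquad r\cdot\re\dot\zeta=-(r_2k_1-r_1k_2)\im Y-\tfrac12r_2\re\kappa<0 .
\]
This contradicts minimality.

\smallskip\noindent\emph{Step 4. Proof of} (ii).
On each leaf, $\zeta_1$ and $\zeta_y\cdot\zeta_y=q-\zeta_1^2$ are rational functions of $q$. If the leaf has a singular point, then by Step 1 it has one with $\zeta_y\cdot\zeta_y\ne0$. Move $q$ into $\{\re q<\mu^2\}$ within $\{\re q<a^2\}$, avoiding $\mu^2$, $1$ and the finitely many zeros of $q-\zeta_1^2$. This path lifts to the leaf by multiplying $\zeta_y$ by a scalar. Its endpoint is regular by (i), contradicting Step 1. If $\wt V$ extends across $q=\mu^2,1$, the maximum principle gives admissible bounds there too.
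\end{proof}

Suppose that $W\in\A^1(a,S)$ with $a\le\min(\mu,S)$. Lemma \ref{prod} and Proposition \ref{ext}(i) give $W\in\A^1(\min(2a,\mu),S+a)$. By iteration, in either growth class,
\begin{equation}\label{boot}
W\in\A^1(a_1,a_1)\quad\Longrightarrow\quad W\in\A^1(\mu)\ \text{ and }\ W^2\in\A^0(2\mu).
\end{equation}

\subsection{Consequences of the sign of $W^2$}
By \eqref{sub}, the conclusion of \eqref{boot} holds with subexponential growth. So Proposition \ref{ext}(ii) applies to $W$ with $a=2\mu$, and $\wt{W^2}$ is an absolutely convergent integral for $|r|<2\mu$.

\begin{lem}\label{pole}
The function $(q-\mu^2)\wt W(0,\cdot)$ is holomorphic near $\Sigma=\{q=\mu^2\}$. Moreover, with $\alpha=\mu/32$ and $\Lambda(t)=\|e^{2\alpha|z|}W(t)\|_4$,
\begin{equation}\label{ces}
\int_{-T}^T\Lambda(t)^8\,dt\le CT,\qquad T\ge1 .
\end{equation}
\end{lem}
\begin{proof}
We use two observations.

(a) If $f$ is holomorphic in a punctured disc and $|f(w)|\le C\operatorname{dist}(w,L)^{-m}$ for a line $L$ through $0$, then $|f(w)|\le C'|w|^{-m}$ near $0$. To see this, average $\log|f|$ over the disc of center $w$ and radius $|w|/2$.

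(b) Let $r,n\in\R^d$ satisfy $|r|<\min(1,2\mu)$, $\la(r)=0$ and $n\cdot\nabla\la(r)\ne0$. Suppose that $\wt W(0,\cdot)/\beta=O(1/|\ve|)$ at $r+\ve n$ as $\ve\to0$. Then
\begin{equation}\label{abel}
\int_{-T}^T\!\int e^{r\cdot z}W^2\,dz\,dt\le CT,\qquad T\ge1.
\end{equation}
Indeed, the integrand in \eqref{duh} is nonnegative at $r\pm n/T$, where $\la=O(1/T)$ takes both signs. This bounds the part $|z|\le T$ of the integral. The rest is $O(1)$, since $W\in\A^1(\mu)$.

First apply (b) with $r_1=0$, $|r|>\mu$ and $n=e_1$. There $\wt W(0,\cdot)$ is bounded and $|\beta|\sim|\ve|$. Finitely many such $r$ give $\mu'>\mu$ with $\int_{-T}^T\int e^{\mu'|y|}W^2\le CT$.

Take $\xi_0\ne0$ small, and work near the point $i\xi_0e_1+\sqrt{\mu^2+\xi_0^2}\,e_2$ of $\Sigma$, with $q$ replacing $\zeta_2$ as a coordinate. For imaginary $\zeta_1$, the last bound and \eqref{duh} give
\[
|\wt W(0,\zeta)|\le C|\re\la|^{-1}\le C|\im q|^{-1}.
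\]
By (a), the Laurent coefficients in $q-\mu^2$ of order $\le-2$ vanish for imaginary $\zeta_1$, hence near this point. Since $\Sigma$ is a connected complex manifold, the first assertion follows from the identity theorem.

Now (b) applies with $|r|=\mu$, $r_1\ne0$ and $n=r$. It gives $\int_{-T}^T\int e^{\mu|z|/2}W^2\le CT$. Finally, $\Lambda\le\|e^{8\alpha|z|}W\|_2^{1/4}\|W\|_6^{3/4}$ yields \eqref{ces}.
\end{proof}

Uniformly in $k$ we have $\re\la(r+ik)=r\cdot(\nabla\omega(k)-ce_1)+O(|r|^2)$. So $|\re\la|\ge\delta>0$ if $r\neq0$ is small and points nearly along $\pm e_1$. For such $r$, \eqref{duh} and \eqref{ces} give
\[
\|e^{r\cdot z}W(t)\|_{H^1}\le C\int e^{-\delta|t-s|}\Lambda(s)^2ds\le C\jb t .
\]
Thus \eqref{boot} applies with polynomial growth, which we use from now on.

\subsection{End of proof of Theorem \ref{T2}}
Fix $\tau$, and put $V=W(t+\tau)-W(t)$ and $P=W(t+\tau)+W(t)$. Both belong to $\A^1(\mu)$, and \eqref{ode} holds with $F=PV$.

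Suppose that $V\in\A^1(a)$ with $a\ge\mu$. Then $F\in\A^0(a+\mu)$, and we check the extra hypothesis of Proposition \ref{ext}(ii). Near $\Sigma$, \eqref{ode} shows that $\wt V(t)$ differs from $e^{\la t}(e^{\la\tau}-1)\wt W(0)$ by a holomorphic function. So it is holomorphic, by \eqref{lambda} and Lemma \ref{pole}.

Near a point with $q=1$ and $\zeta_1\ne0$, use $w=1/\la$ as a coordinate. Since $\wt F$ grows polynomially, \eqref{duh} gives $|\wt V|\le C|\re w|^{-m}$ for some $m$, and $|\wt V|\le C$ for real $w$. By (a), the singularity is removable. The remaining points of $\{q=1\}$ have codimension two. Hence $V\in\A^1(a+\mu)$. By induction, $\|e^{R|z|}V(t)\|_{H^1}$ grows polynomially for every $R$.

For large $R$, let $V_+$ be the projection of $V$ on the transverse frequencies $\jb\eta\le R$, and let $V_-=V-V_+$. Put $Y_\pm=e^{(R\pm\alpha)x}V_\pm$ and
\[
\mathcal Y(t)=\sum_\pm\|(1+|k|/R)\hat Y_\pm(t)\|_2 .
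\]
At the corresponding points $\zeta=(R\pm\alpha+i\xi,i\eta)$,
\[
\beta=\frac12\Big(\frac1{\jb\eta-\zeta_1}-\frac1{\jb\eta+\zeta_1}\Big),
\]
and both denominators have modulus at least $\max(\alpha,|k|-2R)$. Hence $(1+|k|/R)|\beta|\le C$, with $C$ independent of $R$, and $\re\la\le-R$. Since $H^{3/4}\subset L^4$,
\[
\|e^{(R\pm\alpha)x}PV\|_2\le\|e^{2\alpha|x|}P\|_4\big(\|Y_+\|_4+\|Y_-\|_4\big)\le CR^{3/4}\big(\Lambda(t)+\Lambda(t+\tau)\big)\mathcal Y(t).
\]
By \eqref{ode}, Gronwall's lemma and \eqref{ces},
\[
\mathcal Y(t)\le\mathcal Y(s)\exp\big(-R(t-s)+CR^{3/4}(1+|t|+|s|)\big),\qquad s<t.
\]
Take $R$ large and let $s\to-\infty$. We get $V=0$.

So $W$ is independent of $t$, and $W=(c-1-c\Delta)^{-1}W^2>0$. By \cite{GNN,Kw}, $W$ is a translate of $Q_c$. \qed

\section{Averaged sign of the fluxes}

Fix a solution $u$. Let $\mathcal U$ be the family of solutions $u(t_0+t,z_0+z)$ and $u(t_0-t,z_0-z)$, and let $\X$ be the weak $H^1$ closure of their initial data. It is compact, metrizable, and invariant under the flow and translations. Until the end of Section \ref{gen} we assume, for some $\sigma>1$:
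\begin{equation}\label{H}
\text{coherent solutions with data in $\X$ and $v_1\le1$ satisfy }E\le\ga(\sigma)M.
\end{equation}
By Lemma \ref{slow}, this always holds with $\sigma=c_*$.

For $u_n\in\mathcal U$ and $T_n\to\infty$, write
\[
\jb{\varphi,f}_n=\frac1{T_n}\iint\varphi\Big(\frac t{T_n},\frac z{T_n}\Big)f[u_n]\,dz\,dt .
\]
Here $\varphi$ is smooth, bounded with all its derivatives, and compactly supported in time.

\begin{prop}\label{flux}
Let $b>\sigma$, and let $R_b$ be $e-\ga(b)\rho$ or a component of $j-b\rho e_1$. There are $C_0,\theta_0>0$, locally uniform in $b$, such that for $|\theta|\le\theta_0$ and $\varphi\ge0$,
\[
\liminf_{n\to\infty}\ \jb{\varphi,\ D_b+\theta R_b+C_0\theta^2\rho}_n\ge0 .
\]
\end{prop}
\begin{proof}
Let $f=D_b+\theta R_b+C_0\theta^2\rho$.

\smallskip\noindent\emph{Step 1. Coherent solutions.}
Let $U\neq0$ be coherent, with data in $\X$. By Lemma \ref{speed}, the time average of $\int D_b$ is $(v_1-b)(E-\ga(b)M)$. If $v_1=c>1$, then $U$ is a solitary wave by Theorem \ref{T2}. This average is then $\gtrsim(c-b)^2M$, while that of $\int R_b$ is $O(|c-b|M)$. If $v_1\le1$, the two averages are $\gtrsim M$ and $O(M)$, by \eqref{H}. So for $C_0$ large and $\theta_0$ small, the time average of $\int f$ is nonnegative and $f$ is coercive.

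\smallskip\noindent\emph{Step 2. An invariant measure.}
Fix a $\delta$-weight $w$ of the form $Ce^{-a\jb z}$, with $\delta$ small and $\int w^2=1$. Write $[g]=\int w^2g[U]$, a function of $U\in\X$. Let $\pi_n$ be the image of $T_n^{-1}\varphi(t/T_n,z/T_n)\,dt\,dz$ under $(t,z)\mapsto u_n(t,z+\cdot)$. If $g[U]$ commutes with translations and $\int|g|\le CM$, then
\[
\int[g]\,d\pi_n=\jb{\varphi,g}_n+O(1/T_n).
\]
The function $[U^2]$ is continuous on $\X$, vanishes only at $0$, and has bounded integrals. So, along a subsequence realizing the lower limit, $\pi_n$ converges vaguely on $\X\setminus\{0\}$ to a Radon measure $\pi$. Fixed shifts change $\varphi(t/T_n,z/T_n)$ by $O(1/T_n)$, so $\pi$ is invariant under the flow and translations. The measure $\nu=[\rho]\pi$ is finite, by lower semicontinuity.

Let $S=s_f(D)^{1/2}$. Commutators of $\varphi(t/T_n,\cdot/T_n)$ with smooth multipliers of order at most one are $O(1/T_n)$ from $H^1$ to $L^2$. Hence $\jb{\varphi,f^0-|Su|^2}_n\to0$. The function $[|SU|^2]$ is nonnegative and lower semicontinuous on $\X$.

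The function $[f^1]$ is continuous, by \eqref{comm} and local compactness. On a unit cube, interpolation with $L^6$ gives $\|U\|_4^2\le C(w^{-2}[U^2])^{1/4}$. So \eqref{loc} yields
\[
|[f^1]|\le C[U^2]^{1/8}\int w^{3/2}\rho .
\]
Thus the set $[U^2]\le\ve$ contributes $O(\ve^{1/8})$ to the integrals of $[f^1]$ against $\pi_n$ and $\pi$. We conclude that
\begin{equation}\label{lsc}
\liminf\jb{\varphi,f}_n\ge\int\big[|SU|^2+f^1\big]d\pi .
\end{equation}

Let $G$ be bounded, Borel and translation invariant. Insert the factor $1=M^{-1}\int[\rho](U(z+\cdot))\,dz$, and use Fubini's theorem and the invariance of $\pi$. This gives
\begin{equation}\label{mt}
\int G\,[g]\,d\pi=\int G\,M^{-1}\Big(\int g\Big)d\nu .
\end{equation}
So the right side of \eqref{lsc} equals $\int M^{-1}(\int f)\,d\nu$. Taking $g=\rho[U(-t)]$ in \eqref{mt} and using conservation of $M$, we also see that the flow preserves $\nu$ on translation invariant Borel sets. By Birkhoff's theorem and Step 1, it remains to show that $\nu$-almost every $U$ is coherent.

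\smallskip\noindent\emph{Step 3. Typical solutions are coherent.}
Let $G_L=1-M^{-1}\sup_{z'}\int_{|z-z'|<L}\rho$, which decreases to $0$ as $L\to\infty$. For almost every $U$, the forward and backward time averages of $M^{-1}\int j$ exist and have a common value $v$. Likewise, those of $G_L$ exist and tend to $0$ as $L\to\infty$.

For any blow-down of such a $U$, it follows that $\iint\min(1,|z-z'|)\,d\rho_s\,d\rho_s=0$ for almost every $s$, hence for every $s$. So $\rho_s=M\delta_{Z(s)}$, and Lemma \ref{speed} gives $Z(s)=sv$. This is \eqref{coh}.
\end{proof}

\section{Almost monotonicity along rays}

Let $g\ge0$ be smooth and positive exactly on a bounded interval $(b_-,b_+)$, with $b_->\sigma$. For $t>0$ define the bounded functional
\[
\HH_g[u](t)=\int g(b)\int_{x>bt}\big(e-\ga(b)\rho\big)\,dz\,db .
\]
By \eqref{laws},
\begin{equation}\label{dH}
\frac d{dt}\HH_g[u](t)=\frac1t\int g(x/t)\,D_{x/t}\,dz=O(1/t).
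\end{equation}
In this section, blow-downs are measures on $\R$, taken with the map $z\mapsto X=x/T_n$. We always extract a subsequence such that $\HH_g[u_n](T_ns)$ converges locally uniformly on $(0,\infty)$ to some $\HH(s)$.

\begin{lem}\label{self}
The function $\HH$ is nondecreasing. If it is constant on an interval $I$, there are finitely many $c_i\in(b_-,b_+)$ and $m_i>0$ such that, for $s\in I$,
\begin{equation}\label{atoms}
\rho_s=\sum m_i\delta_{c_is},\qquad e_s=\sum\ga(c_i)m_i\delta_{c_is}\qquad\text{on }(b_-s,b_+s).
\end{equation}
\end{lem}
\begin{proof}
For each density $f$, let $\bar f$ be the limit of $\jb{\cdot,f}_n$, as a measure in $(s,X)$. By \eqref{loc}, $|\bar f|\le C\bar\rho$. Proposition \ref{flux} gives $\bar D_b+\theta\bar R_b+C_0\theta^2\bar\rho\ge0$. Taking derivatives with respect to $\bar\rho$ and using continuity in $b$, we may set $b=X/s$. With \eqref{dH}, this shows that $\HH$ is nondecreasing.

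If $\HH$ is constant on $I$, then $\bar D_{X/s}=0$ in the sector $s\in I$, $b_-<X/s<b_+$. So $\bar R_{X/s}=0$ there, that is, $\bar e=\ga(X/s)\bar\rho$ and $\bar j_1=(X/s)\bar\rho$. By \eqref{laws}, the image $m$ of $\rho_s$ under $X\mapsto X/s$ is independent of $s$ on $(b_-,b_+)$.

Let $\delta$ be given by Lemma \ref{light} for all $D_b$ with $b\in[b_-,b_+]$. Suppose $m(\{b_0\})<\delta$. For large $n$, and $s$ in a compact part of $I$, there is then no heavy cube with $x/t$ near $b_0$. Apply Lemma \ref{light} with $w=\chi(x/T_n)+\ve$, where $\chi\ge0$ is a cutoff, and let $n\to\infty$ and $\ve\to0$. We get $\bar D_{X/s}\ge\delta\bar\rho$ near this ray, so $m=0$ near $b_0$. Thus $m$ consists of finitely many atoms.
\end{proof}

Lemma \ref{self} controls only time intervals of bounded ratio. The next result shows that the errors do not accumulate.

\begin{prop}\label{mono}
If $u_n\in\mathcal U$ and $t_n'\ge t_n\to\infty$, then
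\[
\liminf\big(\HH_g[u_n](t_n')-\HH_g[u_n](t_n)\big)\ge0 .
\]
\end{prop}
\begin{proof}
Suppose not. We may assume that $t_n$ maximizes $\HH_g[u_n]$ on $[t_n,t'_n]$, that $\HH_g[u_n](t_n)\to H$, and that $\lim\HH_g[u_n](t_n')<H$. By Lemma \ref{self}, $t_n'/t_n\to\infty$, and the blow-down at scale $t_n$ has $\HH=H$ on $[1,\infty)$. Its speeds $c_i$ divide $(b_-,b_+)$ into finitely many open intervals, which we call \emph{gaps}.

On each gap $J$, replace $g$ by a smooth nonnegative function with the same integrals against $1$ and $\ga$, concentrated near the point $b_J$ defined by $\int_Jg\,(\ga-\ga(b_J))=0$. Call the result $g_0$, and put
\[
\Gamma(c)=\int(g-g_0)(b)\big(\ga(c)-\ga(b)\big)_+db .
\]
Then $\Gamma=0$ outside the gaps. By Jensen's inequality, $\Gamma>0$ in the gaps if $g_0$ is concentrated enough. For any blow-down of the form \eqref{atoms}, with speeds $c_i'$ and masses $m_i'$,
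\begin{equation}\label{diff}
\lim\,(\HH_g-\HH_{g_0})[u_n](T_ns)=\sum m_i'\,\Gamma(c_i')\ge0 .
\end{equation}
In particular $\HH_{g_0}[u_n](t_n)\to H$.

Let $\chi\ge0$ be continuous, compactly supported in the gaps, and equal to $1$ near $\operatorname{supp}g_0$. Let $\tau_n\le t_n'$ be maximal such that
\begin{equation}\label{stop}
\int\chi(x/t)\rho[u_n(t)]\le\delta/2\qquad\text{on }[t_n,\tau_n],
\end{equation}
with $\delta$ as in the previous proof. Then $\tau_n/t_n\to\infty$. On this interval, the heavy cubes are at distance $\gtrsim t$ from the planes $x=bt$, $b\in\operatorname{supp}g_0$. With $\psi$ as in \eqref{psi}, Lemma \ref{light} gives
\[
\frac d{dt}\int\psi(x-bt)\big(e-\ga(b)\rho\big)=\int\psi'(x-bt)D_b\ge-Ce^{-t/C}.
\]
After integration against $g_0$, the differentiated quantity equals $\HH_{g_0}+O(1/t)$. Hence
\begin{equation}\label{low}
\HH_{g_0}[u_n]\ge H-o(1)\qquad\text{on }[t_n,\tau_n].
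\end{equation}

Now blow down at scale $\tau_n$. The limit $\HH$ is nondecreasing and at most $H$ on $(0,1]$. A diagonal argument gives scales $t_n\ll T_n\ll\tau_n$ at which the limit is the constant $\HH(0^+)$. Lemma \ref{self}, \eqref{diff} and \eqref{low} then give $\HH(0^+)\ge H$. So $\HH=H$ on $(0,1]$.

Thus the blow-down at scale $\tau_n$ has the form \eqref{atoms} up to $s=1$. By \eqref{diff} and \eqref{low}, none of its speeds lies in a gap. So the integral in \eqref{stop} tends to $0$ at $t=\tau_n$, which forces $\tau_n=t_n'$ for large $n$. Then $\HH_g[u_n](t_n')\to H$, a contradiction.
\end{proof}

\section{End of proof of Theorems \ref{T1} and \ref{T3}}

\subsection{Resolution under assumption \eqref{H}}\label{gen}
We prove the conclusion of Theorem \ref{T1} for every $b>\sigma$. Taking $\sigma=c_*$ gives Theorem \ref{T1}.

\smallskip\noindent\emph{Step 1. Asymptotic speeds.}
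By Proposition \ref{mono}, $\HH_g[u](t)$ converges as $t\to+\infty$, for every $g$. So every blow-down of $u$ has the form \eqref{atoms} on $X>\sigma s$. Its speeds are bounded, since $|e_s|\le C\rho_s$. By tightness,
\[
\lim_{t\to\infty}\HH_g[u](t)=\int g(b)\sum_im_i\big(\ga(c_i)-\ga(b)\big)_+db ,
\]
and these limits determine the $c_i$ and $m_i$. Hence, on $(\sigma,\infty)$, the images of $\rho(t)$ and $e(t)$ under $z\mapsto x/t$ converge to $\sum m_i\delta_{c_i}$ and $\sum\ga(c_i)m_i\delta_{c_i}$. Only finitely many $c_i$ are $\ge b$. Fix one of them, $c$, with mass $m$.

\smallskip\noindent\emph{Step 2. Intermediate scales.}
Put $f=e-\ga(c)\rho$ and $f_+=\sum_{c_i>c}(\ga(c_i)-\ga(c))m_i$. Let $\chi$ increase smoothly from $0$ to $1$, with $\chi'>0$ exactly on $(-1,1)$ and $\chi(s)+\chi(-s)=1$. We claim that
\begin{equation}\label{cut}
\int\chi\Big(\frac{x-x_n}{R_n}\Big)f(t_n)\to f_+\qquad\text{if }\ \frac{x_n}{t_n}\to c\ \text{ and }\ 1\ll R_n\ll t_n .
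\end{equation}
Take $g(b)=\ve^{-1}\chi'((b-c)/\ve)$ with $\ve$ small, so that $\HH_g(t)=\int\chi(\frac{x-ct}{\ve t})f+O(\ve)$. Let $a_n=R_n/\ve$. Apply Proposition \ref{mono} to $u(t_n-a_n+t,\,(x_n-ca_n)e_1+z)$ between the times $a_n$ and $t_n$. By Step 1, the upper limit of the integral in \eqref{cut} is at most $f_++O(\ve)$.

Apply it next to $u(t_n+a_n-t,\,(x_n+ca_n)e_1-z)$ between $a_n$ and $t_n/2$. This gives
\[
\limsup\int\Big(1-\chi\Big(\frac{x-x_n}{R_n}\Big)\Big)f(t_n)\le E(u)-\ga(c)M(u)-f_++O(\ve).
\]
The two bounds prove \eqref{cut}.

Now let $z_n=(x_n,y_n)$ with $x_n/t_n\to c$, let $u_n=u(t_n+\cdot,z_n+\cdot)$, and let $1\ll T_n\ll t_n$. For $\phi\in C_c^\infty(\R)$ and $L>0$, \eqref{laws} and \eqref{cut} give
\[
\Big\langle\phi(s)\chi'\Big(\frac{X-cs}L\Big),D_c\Big\rangle_n=-L\int\phi'(s)\int\chi\Big(\frac{x-cT_ns}{LT_n}\Big)f[u_n(T_ns)]\,dz\,ds\to0 .
\]
Every nonnegative $\varphi\in C_c^\infty(\R^{1+d})$ is dominated by such a test function. Proposition \ref{flux} therefore gives first $\jb{\varphi,D_c}_n\to0$, and then $\jb{\varphi,j-c\rho e_1}_n\to0$. So every blow-down on $\R^d$ at these scales satisfies
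\begin{equation}\label{transport}
\partial_s\rho_s+c\,\partial_X\rho_s=0 .
\end{equation}

\smallskip\noindent\emph{Step 3. Weak limits are solitary waves.}
With $u_n$ as above, suppose that $u_n(0)\rightharpoonup U(0)\ne0$. We claim that $U$ is coherent with velocity $ce_1$. Otherwise, using tightness, there are $\ve,L>0$ and times $\tau_l$ of one sign, with $T_l:=|\tau_l|\to\infty$, such that $\rho[U(\tau_l)]$ has mass at least $\ve$ in
\[
\{|z-c\tau_le_1|\ge\ve T_l,\ |z|\le LT_l\}.
\]
We may assume that $\rho[u_n(0)]$ converges vaguely to a finite measure. So we can choose $n_l$ so large that $t_{n_l}\gg T_l$, that $\rho[u_{n_l}(\tau_l)]$ has mass at least $\ve/2$ in the same set, and that $\rho[u_{n_l}(0)]$ has mass $o(1)$ in $T_l^{1/2}\le|z|\le T_l^2$. The blow-down at scale $T_l$ is supported at the origin when $s=0$. At $s=\operatorname{sgn}\tau_l$ it has mass away from $cse_1$. This contradicts \eqref{transport}. By Theorem \ref{T2}, $U(0)$ is a translate of $Q_c$.

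\smallskip\noindent\emph{Step 4. Strong convergence.}
Let $\vartheta\in C_c^\infty(\sigma,\infty)$ equal $1$ near $c$ and vanish near the other speeds. Given $t_n\to\infty$, apply the $H^1$ profile decomposition \cite{HK} to $\vartheta(x/t_n)u(t_n)$. By Steps 1 and 3, every nonzero profile is a translate of $Q_c$. So along a subsequence,
\[
\vartheta(x/t_n)u(t_n)=\sum_{i=1}^{N_c}Q_c(\cdot-z_{i,n})+r_n,
\]
where the centers diverge from one another, $\|r_n\|_3\to0$, and $M$ and $E$ decouple. By Step 1,
\[
m=N_cM(Q_c)+\lim\|r_n\|_{H^1}^2,\qquad \ga(c)m=N_c\ga(c)M(Q_c)+\lim\|r_n\|_2^2 .
\]
Since $\ga(c)>1$, it follows that $r_n\to0$ in $H^1$. Also $N_c=m/M(Q_c)$ does not depend on the sequence. Thus the decomposition holds for all $t\to+\infty$, with some centers $z_i(t)$.

By weak continuity of the flow, each point $z_i(t)+c\tau e_1$ lies within $o(1)$ of exactly one center at time $t+\tau$, uniformly for $0\le\tau\le1$. Labeling the centers inductively on unit time intervals gives $z_i(t)=cte_1+o(t)$. Summing over the speeds $c\ge b$ proves \eqref{res}. \qed

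\subsection{Proof of Theorem \ref{T3}}
After scaling, the Hessian of $c_0M-E$ at $Q_{c_0}$ is a positive multiple of $-\Delta+1-2Q$. This operator has one negative eigenvalue, and its kernel is spanned by the derivatives of $Q$ \cite{Kw,We}. Since $\frac d{dc}M(Q_c)>0$, the criterion of \cite{We,GSS} gives orbital stability. That is, given $\ve>0$ and data close enough to $Q_{c_0}$, there is $z(t)$ with $\|u(t)-Q_{c_0}(\cdot-z(t))\|_{H^1}\le\ve$ for all $t\in\R$.

Each element of $\X$ is therefore within $\ve$ of $0$ or of a translate of $Q_{c_0}$. By conservation of $M$, the same alternative holds along its whole orbit. Fix $\sigma\in(1,b)$. In the first case, $E\le(1+C\ve)M\le\ga(\sigma)M$. In the second, $M^{-1}\int j_1=c_0+O(\ve)$, so a coherent solution has $v_1>1$ by Lemma \ref{speed}. Thus \eqref{H} holds for small $\ve$, and Section \ref{gen} gives \eqref{res}.

Each $Q_{c_i}$ in \eqref{res} belongs to $\X$ and has $M(Q_{c_i})\ge M(Q_b)$. So $c_i$ is close to $c_0$, and conservation of $M$ gives $N\le1$. Finally, continuous dependence on unit time intervals shows that $z(t)$ moves with mean velocity close to $c_0e_1$. Hence $N=1$. \qed

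\end{document}
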